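# Invariant exceptional collections on toric varieties: a proof of the Merkurjev–Panin conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every split smooth projective toric variety, over any field, has a full exceptional collection permuted by the automorphism group of its fan. The same holds for projective toric orbifolds over $\mathbb C$. Hence the geometric Grothendieck group of every smooth projective toric variety is a permutation Galois module, which answers a 1997 question of Merkurjev and Panin. The best previous general result assumed that the variety is Fano.

## 1. Introduction

Blume [Bl] studies the Weyl group symmetry of the Losev–Manin spaces and of the other toric varieties $X(R)$ whose fans consist of Weyl chambers. In types $A,B,C$ he identifies the quotient with the coarse space of a toric orbifold. As he notes, this orbifold is not the quotient stack, since its stabilizers are abelian. To understand the quotient stack, or the twisted forms of a toric variety, one must know how the symmetries of the fan act on sheaves. The central problem is the following.

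**Question** (Merkurjev–Panin [MP, after Corollary 7.8]). Let $X$ be a smooth projective toric variety over a field $k$, with a possibly non-split torus. Is $K_0(X_{k^s})$ a permutation Galois module?

The categorical version asks for a full exceptional collection permuted by the symmetries of the fan. It was raised in [BDM, Question 1.5] and [CT], and is called the *geometric Merkurjev–Panin conjecture* in [EHLZ].

### Previous results

- Kawamata [Ka] constructed full exceptional collections on split projective toric orbifolds. They need not respect any symmetry.
- Merkurjev and Panin showed that $K_0$ is a direct summand of a permutation module. Erman, Hanlon, Liu and Zheng [EHLZ] found an invariant collection in the Cox category, which contains $D^b(X)$.
- Invariant collections were found for surfaces and some Fano families [BDM], for Losev–Manin spaces [CT], and for stellahedral varieties and $X(B_n)$ [Sa].
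- Gui, Qin, Shen and Xiong [GQSX] proved that the *rational* cohomology is a permutation representation. Stembridge [St] had shown this for Weyl groups acting on $X(R)$.
- Wuebben [Wu] proved the conjecture for smooth complex toric *Fano* varieties. He deduced the $K_0$ statement for their forms over any field, and the categorical statement for their forms in characteristic zero.

### New results

Let $\Sigma$ be a complete projective simplicial fan in a lattice $N$ of rank $n\ge1$, with a nonzero lattice vector $b_\rho$ chosen on each ray $\rho$. Let $G\subset GL(N)$ be the finite group preserving these data, and let $X$ be the associated toric orbifold over a field $k$. Throughout, $\operatorname{Hom}$ denotes the derived Hom complex.

**Theorem A.** *Assume that $X$ is a smooth variety and $k$ is arbitrary, or that $k=\mathbb C$. Then there are a finite $G$-set $P$, a $G$-invariant function $\operatorname{ht}:P\to\mathbb R$, and objects $E_p\in D^b(X)$ for $p\in P$, such that:*

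1. *$\operatorname{Hom}(E_p,E_p)=k$, and $\operatorname{Hom}(E_p,E_q)=0$ if $p\ne q$ and $\operatorname{ht}(p)\le \operatorname{ht}(q)$;*
2. *the $E_p$ generate $D^b(X)$;*
3. *there are isomorphisms $g_*E_p\cong E_{gp}$, for $g\in G$, satisfying the cocycle condition.*

Thus the $E_p$, ordered by decreasing height, form a full exceptional collection. Each $G$-orbit is an orthogonal block, and $K_0(X)\cong\mathbb Z[P]$.

**Corollary B.** *Let $X'$ be a variety over any field $k$ such that $X'_{k^s}$ is a smooth projective toric variety. Then $K_0(X'_{k^s})$ is a permutation Galois module. Moreover there are finite-dimensional division $k$-algebras $D_i$ with*
$$D^b(X')=\langle D^b(D_1),\dots,D^b(D_m)\rangle,\qquad K_*(X')\cong\textstyle\bigoplus_i K_*(D_i).$$

**Corollary C.** *If a finite group $\Gamma$ acts on a smooth projective complex toric variety $X$, then $D^b([X/\Gamma])$ has a full exceptional collection.*

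These results apply to $X(R)$ and its Weyl group for every root system, including types $D$, $E$ and $F$. Already $X(A_3)$ is not Fano.

### Method and credit

The objects $E_p$ correspond to Lefschetz thimbles of an invariant mirror potential. That thimbles form exceptional collections is an idea of Kontsevich and Seidel [Se], applied to toric Fano varieties in [FZ, Wu]. Invariant Morse perturbations are used in [GQSX, Wu].

Outside the Fano case the usual Laurent polynomial need not be the right mirror. In the spirit of tropical localization [Ab], we keep only a bounded part of it and extend that part homogeneously (§3). We then work directly with sheaves and a conformally symplectic flow (§§4–8). We use no Floer theory, and we never have to identify the skeleton of a fibre. The sheaf arguments borrow lenses from [GV], wrapping from [Kuo], and contraction onto a skeleton from [NS].

## 2. Sheaf-theoretic tools

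### 2.1. Quoted results

For a manifold $\mathcal M$, let $Sh(\mathcal M)$ be the unbounded derived $\infty$-category of sheaves of $k$-vector spaces. We write $SS$ for microsupport, and a dot for removal of the zero section. For a closed conic set $\Omega\subset\dot T^*\mathcal M$, the subcategory $Sh_\Omega$ consists of the sheaves with $\dot{SS}\subset\Omega$.

On $\mathcal M\times\mathbb R$, covectors are written $(x,t;\xi,\tau)$ and $\pi$ is the projection to $\mathcal M$. Our sign convention is $SS(k_{[0,\infty)})\subset\{\tau\ge0\}$. Hamiltonian vector fields are $X_H=\partial_\xi H\,\partial_x-\partial_xH\,\partial_\xi$.

We use the microlocal Morse lemma and the standard microsupport estimates of [KS, §5.4], together with the facts below. For unbounded complexes see [RS] and [Gu, Part 1].

**(F1)** If $\dot{SS}A\cap\dot{SS}B=\emptyset$, then $SS\,\mathcal Hom(A,B)\subset SS\,B-SS\,A$. If moreover $A$ is cohomologically constructible, then $\mathcal Hom(A,B)=\mathcal Hom(A,k)\otimes B$ [KS, 5.4.14].

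**(F2)** $Sh_\Omega$ is closed under limits and colimits [GV, §3]. So by (F1), $\operatorname{Hom}(A,-)$ commutes with colimits on $Sh_\Omega$ if $A$ is cohomologically constructible and compactly supported, and $\dot{SS}A\cap\Omega=\emptyset$.

**(F3)** If $\mathcal G\in Sh(\mathcal M\times\mathbb R)$ has compact support and its microsupport lies in $\{\tau\ge0\}$ or in $\{\tau\le0\}$, then $\pi_!\mathcal G=0$ [KS, 5.2.3].

**(F4)** Suppose that near a nonzero covector $z=(x,d\phi_x)$ the set $SS\,\mathcal G$ lies in a smooth conic Lagrangian transverse to the graph of $d\phi$. Then the *microstalk* $(\Gamma_{\{\phi\ge\phi(x)\}}\mathcal G)_x$ is independent of such $\phi$ up to shift, and it vanishes exactly when $z\notin SS\,\mathcal G$ [KS, 6.6.1, 7.5.3]. The sheaf is *simple* at $z$ if the microstalk has total dimension one.

**(F5)** [GKS, §3] Let $\Phi_s$ be a homogeneous Hamiltonian isotopy of $\dot T^*\mathcal M$ with Hamiltonian $h$. It has a quantizing kernel, unique up to unique isomorphism. This gives autoequivalences $K_s$ of $Sh(\mathcal M)$ with
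$$\dot{SS}(K_sF)=\Phi_s(\dot{SS}F).$$
They preserve simple sheaves (see also [KS, 7.5.11]), and they form a group if $\Phi$ is a flow.

The sheaves $K_sF$ are the slices of a *family* $\mathcal F$ on $\mathcal M\times\mathbb R$. The nonzero covectors in $SS\,\mathcal F$ have the form $\Phi_s(z)-h\,ds$ with $z\in\dot{SS}F$. If $F$ has compact support, the support of $\mathcal F$ is proper over $\mathbb R$. The construction also works with several parameters [GKS, Remark 3.9].

### 2.2. The coherent–constructible correspondence

Let $M$ be the dual lattice of $N$, and fix $G$-invariant Euclidean norms. Put
$$\mathbb T=M_{\mathbb R}/2\pi M,\qquad Y=T^*\mathbb T=\mathbb T\times N_{\mathbb R},\qquad\theta_\rho=\langle\theta,b_\rho\rangle.$$
Each $\xi\in N_{\mathbb R}$ is uniquely a sum $\sum\xi_\rho b_\rho$ in which $\xi_\rho\ge0$ and the rays with $\xi_\rho>0$ span a cone of $\Sigma$. Define locally Lipschitz functions
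$$r=\sum\xi_\rho,\qquad w=\sum\xi_\rho e^{i\theta_\rho},\qquad u=w/r,\qquad a^\gamma=\operatorname{Re}(e^{-i\gamma}u).$$
The last two are defined on $\dot Y$, and $|u|\le1$. Put
$$\Lambda=\{u=1\}=\{(\theta,\xi)\in\dot Y:\ \theta_\rho\in2\pi\mathbb Z\text{ whenever }\xi_\rho>0\}.$$

**Theorem 2.1** ([Kw, Theorem 1.3] for $k=\mathbb C$; [BH, Theorem C and the remark after Theorem A] for smooth varieties over any $k$). *There is a $G$-equivariant equivalence $D_{qc}(X)\simeq Sh_\Lambda(\mathbb T)$. It identifies $D^b(X)$ with the compact objects.*

We have composed the cited equivalence, which originates in [FLTZ], with $\theta\mapsto-\theta$. The cited functor sends the structure sheaf of the chart of $\sigma$ to the pushforward of the dualizing sheaf of $\operatorname{Int}\sigma^\vee$, lets monomials act by translations, and glues over $\Sigma$. It involves no choices, so it is equivariant by transport of structure. Compare [Tr, §2].

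### 2.3. Four lemmas

**Lemma 2.2.** *Let $\mathcal A,\mathcal B\in Sh(\mathcal M\times\mathbb R)$ have $\operatorname{supp}\mathcal A\cap\operatorname{supp}\mathcal B$ compact and $\dot{SS}\mathcal A\cap\dot{SS}\mathcal B=\emptyset$. Suppose that $\tau'\ge\tau$ whenever $(x,t;\xi,\tau)\in SS\mathcal A$ and $(x,t;\xi,\tau')\in SS\mathcal B$. Then $\operatorname{Hom}(\mathcal A,\mathcal B)=0$. The same holds if always $\tau'\le\tau$.*

*Proof.* The sheaf $\mathcal Hom(\mathcal A,\mathcal B)$ has compact support. By (F1) its microsupport avoids $-dt$, respectively $dt$. Apply the microlocal Morse lemma. ∎

The *track* of a family $\mathcal F$ over $[s_1,s_2]$ is the union of the sets $\dot{SS}\mathcal F_s$ for $s_1\le s\le s_2$.

**Lemma 2.3.** *Suppose that $\dot{SS}A$ misses the track, and that $A$ or $\mathcal F_{s_1}$ has compact support. Then, naturally in $A$,*
$$\operatorname{Hom}(A,\mathcal F_{s_1})\cong \operatorname{Hom}(A,\mathcal F_{s_2}),\qquad \operatorname{Hom}(\mathcal F_{s_2},A)\cong \operatorname{Hom}(\mathcal F_{s_1},A).$$
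*If $\mathcal M$ is compact and $h>0$ on the track, both are induced by a morphism $\mathcal F_{s_1}\to\mathcal F_{s_2}$ independent of $A$.*

*Proof.* The maps $\mathcal F_{s_1}\leftarrow\pi_!\mathcal F_{[s_1,s_2]}\to\mathcal F_{s_2}$ have fibres $\pi_!\mathcal F_I$, with $I=(s_1,s_2]$ and $I=[s_1,s_2)$ respectively. For a covector $(\xi,\tau)\in SS\mathcal F_I$, either $\xi$ lies in the track, or $\xi=0$ and $\tau$ has a sign determined by $I$. Lemma 2.2, applied to $\pi^*A$ and $\mathcal F_I$ in either order, gives the isomorphisms.

If $h>0$, then $SS\mathcal F_{(s_1,s_2]}\subset\{\tau\le0\}$, so the left arrow is invertible by (F3). ∎

For $F\in Sh(\mathbb T)$ put $\hat F=F\boxtimes k_{[0,\infty)}$.

**Lemma 2.4.** *If $\mathcal B\in Sh(\mathbb T\times\mathbb R)$ has compact support and microsupport in $\{\tau\ge0\}$, then $\operatorname{Hom}(\mathcal B,\hat F)=\operatorname{Hom}(\mathcal B|_{t=0},F)$.*

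*Proof.* We have $\hat F=\Gamma_{\{t>0\}}\pi^*F$, so the left side is $\operatorname{Hom}(\pi_!\mathcal B_{t>0}[1],F)$. By (F3), $\pi_!\mathcal B_{t\ge0}=0$. Hence $\pi_!\mathcal B_{t>0}[1]\cong\mathcal B|_{t=0}$. ∎

We identify the rays in $\{\tau>0\}\subset T^*(\mathbb T\times\mathbb R)$ with points $(y,t)\in Y\times\mathbb R$, where $y=(\theta,\xi/\tau)$.

Let $D\subset\mathbb T$ be a small open ball. Let $\psi$ and $f\ge0$ be smooth functions on $\mathbb T$ with $\{f>0\}=D$. Put
$$U_c=\{t+\psi<cf\},\qquad L_c=\{((\theta,d\psi-c\,df),\,cf-\psi):\theta\in\bar D\}.$$
Thus $L_c$ is the outward conormal of $U_c$ over $\bar D$. The *lens* is the sheaf $B=k_{U_1\setminus U_{-1}}$. It has compact support, and $\dot{SS}B\subset L_{-1}\cup L_1$. It is cohomologically constructible, because a homeomorphism of a chart makes $U_1\setminus U_{-1}$ semialgebraic.

Its *centre* $z$ is the point of $L_0$ over the centre of $D$. Let $x\in\mathbb T\times\mathbb R$ be the base point of $z$.

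**Lemma 2.5.** *If $SS\,\mathcal G\cap\bigcup_{|c|\le1}L_c\subset\{z\}$, then $\operatorname{Hom}(B,\mathcal G)\cong(\Gamma_{\{t+\psi\ge0\}}\mathcal G)_x$.*

*Proof.* The left side is the fibre of $\Gamma(U_1,\mathcal G)\to\Gamma(U_{-1},\mathcal G)$. By the noncharacteristic deformation lemma [KS, 2.7.2], we may replace $U_{-1}$ by $U_0$, and $U_1$ by $U_c$ for any $c\in(0,1]$. So it equals $\Gamma(U_c,\mathcal H)$, where $\mathcal H=\Gamma_{\{t+\psi\ge0\}}\mathcal G$.

Let $\Delta=\{t+\psi=0,\ \theta\in\bar D\}$. Every neighbourhood of this compact set contains $U_c\setminus U_0$ for small $c$. Therefore
$$\operatorname{colim}_{c\to0}\Gamma(U_c,\mathcal H)=\operatorname{colim}_{c\to0}\Gamma\big(\Delta,(\Gamma_{U_c}\mathcal H)|_\Delta\big).$$
Over $D$, the stalks of $(\Gamma_{U_c}\mathcal H)|_\Delta$ are those of $\mathcal H$, and they vanish except at $x$. Over $\partial D$ they vanish by the hypothesis and the triangle $\Gamma_{\{t+\psi\ge cf\}}\mathcal G\to\mathcal H\to\Gamma_{U_c}\mathcal H$. So the colimit is $\mathcal H_x$. ∎

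## 3. An invariant potential

For a smooth function $W:Y\to\mathbb C$ put
$$H^\gamma=-\operatorname{Im}(e^{-i\gamma}W),\qquad J=\operatorname{Im}\sum_l\overline{\partial_{\xi_l}W}\,\partial_{\theta_l}W,$$
in any dual linear coordinates. Direct calculation gives
$$X_{H^\gamma}W=e^{i\gamma}J.\tag{1}$$

**Proposition 3.1.** *For every $\epsilon\in(0,10^{-3}]$ there are a smooth $G$-invariant function $W:Y\to\mathbb C$ and a finite set $P\subset\{|\xi|<1\}$ with the following properties.*

- **(W1)** *On $\{|\xi|\ge3\}$, $W$ equals a smooth function $W_\infty$ on $\dot Y$ that is homogeneous of degree one in $\xi$. It satisfies $|W_\infty-w|\le\epsilon r$.*
- **(W2)** *For every $\gamma$, along every trajectory of $H^\gamma_\infty=-\operatorname{Im}(e^{-i\gamma}W_\infty)$, at almost every time,*
$$|\dot r/r-a^\gamma|\le\epsilon,\qquad \dot a^\gamma\ge1-(a^\gamma)^2-\epsilon.$$
- **(W3)** *$J>0$ off $P$. On $\{|\xi|<2\}$, $W$ is holomorphic for a $G$-invariant complex structure making $d\xi\wedge d\theta$ Kähler. Its critical points there are the points of $P$, and they are nondegenerate.*

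*Proof.* Let $\partial_\rho$ be the derivative in $\xi$ along $b_\rho$. Say that smooth functions $V_j$ *approximate $w$* if, uniformly on each compact set, the $dV_j$ are bounded and
$$V_j\to w,\qquad\partial_\theta V_j\to\partial_\theta w,\qquad \xi_\rho(\partial_\rho V_j-e^{i\theta_\rho})\to0\quad\text{for all }\rho.$$

*Step 1: holomorphic approximations.* By projectivity and averaging, there is a $G$-invariant strictly convex piecewise linear function $h$ on $\Sigma$. For $x\in M_{\mathbb R}$ put
$$c_\rho=\exp\big(\langle x,b_\rho\rangle-jh(b_\rho)\big),\qquad\xi=\sum c_\rho b_\rho .$$
The map $x\mapsto\xi$ is the gradient of the superlinear function $\sum c_\rho$. Its Hessian $\mathsf M=\sum c_\rho\,b_\rho\otimes b_\rho$ is positive definite, so the map is a diffeomorphism. The coordinate $x+i\theta$ makes $Y$ a complex algebraic torus on which $d\xi\wedge d\theta$ is Kähler. The function
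$$V_j=\sum c_\rho e^{i\theta_\rho}$$
is an invariant Laurent polynomial. We show that the $V_j$ approximate $w$.

Let $\xi$ range over a bounded part of a maximal cone $\sigma$. Let $h_\sigma$ be the linear function equal to $h$ on $\sigma$. By convexity and the Lagrange condition, $(c_\rho)$ minimizes
$$\sum c_\rho\big(\log c_\rho-1+jh(b_\rho)\big)$$
among nonnegative vectors with $\sum c_\rho b_\rho=\xi$. Compare with the vector $(\xi_\rho)$ and use $c(\log c-1)\ge-1$. This gives
$$j\sum_{\rho\not\subset\sigma}c_\rho\big(h(b_\rho)-h_\sigma(b_\rho)\big)=O(1).$$
By strict convexity, $c_\rho=O(1/j)$ for $\rho\not\subset\sigma$. Hence $c_\rho-\xi_\rho=O(1/j)$ for all $\rho$, which proves the first two limits.

Now fix a ray $\rho_0$ and put $v_\rho=\partial_{\rho_0}c_\rho=c_\rho\langle\mathsf M^{-1}b_{\rho_0},b_\rho\rangle$. Cramer's rule and the Cauchy–Binet formula give the classical weighted least-squares identity
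$$v=\sum_I\frac{\det(b_I)^2\prod_{\rho\in I}c_\rho}{\det\mathsf M}\;v^I .$$
Here $I$ runs over the sets of rays for which $b_I=(b_\rho)_{\rho\in I}$ is a basis, and $v^I$ is the coordinate vector of $b_{\rho_0}$ in that basis. The coefficients sum to one. So $v$ is bounded independently of $j$ and $\xi$.

Also $\sum v_\rho b_\rho=b_{\rho_0}$, and therefore $\sum v_\rho^2/c_\rho=v_{\rho_0}/c_{\rho_0}$. Thus $c_{\rho_0}v_\rho^2=O(1/j)$ for $\rho\not\subset\sigma$, and $\xi_{\rho_0}v_\rho\to0$ for these $\rho$. If $\rho_0\subset\sigma$, the relation $\sum v_\rho b_\rho=b_{\rho_0}$ now gives $\xi_{\rho_0}(v_\rho-\delta_{\rho\rho_0})\to0$ for all $\rho$. If $\rho_0\not\subset\sigma$, then $\xi_{\rho_0}=0$. This proves the third limit.

*Step 2: invariant Morse perturbation* (compare [GQSX] and [Wu, Lemma 2.1]). Choose a finite-dimensional $G$-stable space $\mathcal V$ of Laurent polynomials that contains $V_j$ and surjects onto the 2-jets at any $|G|$ distinct points. By averaging, $\mathcal V^G$ surjects onto the $G_y$-invariant 2-jets at each point $y$.

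In logarithmic coordinates, $G_y$ acts by the complexification of a real representation, so it preserves a nondegenerate quadratic form. Hence the elements of $\mathcal V^G$ with a degenerate critical point at $y$ have codimension greater than $\dim_{\mathbb C}Y^{G_y}$. There are finitely many stabilizers, so a generic element of $\mathcal V^G$ has only nondegenerate critical points. Replace $V_j$ by such an element within $C^1$-distance $1/j$ on $\{|\xi|\le j\}$.

*Step 3: homogeneous extension.* Choose a smooth function $m\ge1$ of $|\xi|$ that equals $1$ for $|\xi|\le2$ and equals $|\xi|$ for $|\xi|\ge3$. Put $W_j(\theta,\xi)=mV_j(\theta,\xi')$, where $\xi'=\xi/m$. Then
$$\partial_\rho W_j=(\partial_\rho V_j)(\theta,\xi')+\Big(V_j-\sum_{\rho'}\xi'_{\rho'}\partial_{\rho'}V_j\Big)(\theta,\xi')\,\partial_\rho m .$$
The expression in large brackets tends to zero. So the $W_j$ approximate $w$.

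On $\mathbb T\times\sigma$, the functions $(\theta_\rho,\xi_\rho)_{\rho\subset\sigma}$ are restrictions of local Darboux coordinates. In these coordinates, uniformly for $|\xi|\le4$ and all $\gamma$, we have $J=r+o(1)$ for $W_j$. Hamilton's equations give
$$\dot\xi_\rho=\xi_\rho\cos(\theta_\rho-\gamma)+o(1),\qquad\xi_\rho\dot\theta_\rho=-\xi_\rho\sin(\theta_\rho-\gamma)+o(1).$$
Two Lipschitz functions of time have the same derivative almost everywhere on the set where they agree. So almost everywhere
$$\dot w=e^{i\gamma}r+o(1),\qquad\dot r=\operatorname{Re}(e^{-i\gamma}w)+o(1).$$

Take $W=W_j$ with $j$ large. By homogeneity we obtain (W1), (W2), and $J>0$ for $|\xi|\ge1$. On $\{|\xi|<2\}$ we have $W=V_j$. There $X_{H^\gamma}$ is the Kähler gradient of $\operatorname{Re}(e^{-i\gamma}W)$, and $J$ is its squared norm. This proves (W3). ∎

By (W2), $\dot a^\gamma\ge\epsilon/2$ when $a^\gamma$ lies in a neighbourhood of $[-1+\epsilon,1-\epsilon]$. Hence:

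> **(∗)** For $|c|\le1-\epsilon$, each of the conditions $a^\gamma\ge c$ and $a^\gamma>c$ is preserved in forward time. If $a^\gamma\ge-1+\epsilon$ initially, then $a^\gamma\ge1-\epsilon$ after time $4/\epsilon$.

Since $|u|\le 1$, the inequality $a^\gamma\ge1-\epsilon$ implies $|u-e^{i\gamma}|\le\sqrt{2\epsilon}$.

## 4. An expanding flow

### 4.1. Choices

We make the following choices in order.

**Test balls and $\epsilon$.** Objects of $Sh_\Lambda$ are locally constant on the finitely many connected strata of the arrangement $\{\theta_\rho\in2\pi\mathbb Z\}$ [KS, 8.4.1]. Pick a point $x_i$ in each stratum and a small open ball $O_i$ centred there.

If $(\theta,\xi)\in\Lambda$ and $\theta\in\bar O_i$, then $\langle\theta-x_i,\xi\rangle=0$. So $\Lambda$ contains no conormal to a sphere in $\bar O_i$ centred at $x_i$. By the microlocal Morse lemma,
$$\Gamma(O_i,F)=F_{x_i}\qquad\text{for }F\in Sh_\Lambda.\tag{2}$$
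Choose $\epsilon\le10^{-3}$ such that $\operatorname{Re}u\le1-3\epsilon$ on every $\dot{SS}(k_{O_i})$. Fix $W$ and $P$ as in Proposition 3.1.

**Angles.** For $p\in P$, let $\ell^\gamma_p\subset T_pY$ be the positive eigenspace of the Hessian of $\operatorname{Re}(e^{-i\gamma}W)$ for the Kähler metric. In suitable unitary coordinates the Hessian of $W$ is $\sum\lambda_lz_l^2$ with $\lambda_l>0$. Then $\ell_p^\gamma=e^{i\gamma/2}\mathbb R^n$. This subspace is Lagrangian, and it is transverse to the cotangent fibre except for finitely many $\gamma$ modulo $2\pi$.

Choose an interval $[\gamma_0-5\mu,\gamma_0+5\mu]\subset(\pi-\epsilon,\pi+\epsilon)$, with $\mu>0$, that contains none of these exceptional angles and no argument of a nonzero difference $W(q)-W(p)$, $p,q\in P$. Put
$$\alpha=\gamma_0-3\mu,\qquad\beta=\gamma_0+3\mu,\qquad \operatorname{ht}=\operatorname{Im}(e^{-i\gamma_0}W).$$
For $\gamma\in[\alpha,\beta]$ define
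$$C_\gamma=\{z\in\mathbb C^*:|\arg(e^{-i\gamma}z)|\le\mu\},$$
$$S^\gamma=\{y\in\dot Y:\ a^\gamma\ge1-\epsilon,\ |\arg(e^{-i\gamma}W_\infty)|\le2\mu\}.$$
The sets $S^\gamma$ are closed and conic, and they miss $\Lambda$. Also $S^\alpha\cap S^\beta=\emptyset$.

**The vector fields.** Choose a smooth invariant function $\chi$, supported in $\{|\xi|<2\}$, such that $Z=\xi\partial_\xi+X_\chi$ vanishes on $P$. Then $|ZW|/J$ is bounded. Indeed, near $P$ the numerator vanishes to second order and $J$ is comparable to the squared distance, and at infinity both are homogeneous of degree one.

Let $\varphi_s^\gamma$ be the flow of $X_{H^\gamma}+\nu Z$, which is complete. By (1) we can fix $\nu\in(0,\epsilon]$ so small that, for all $\gamma\in[\alpha,\beta]$,
$$W(\varphi^\gamma_sy)-W(y)\in C_\gamma\qquad(y\notin P,\ s>0).\tag{3}$$
We also take $\nu$ so small that each $p\in P$ is a hyperbolic fixed point of $\varphi^\alpha$ with an $n$-dimensional local stable manifold $N_p$.

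### 4.2. Bounded orbits

Choose $R_0$ with $\{r\ge R_0\}\subset\{|\xi|>3\}$, and put $c_\epsilon=e^{8/\epsilon}$. Let $\mathcal N^\gamma$ be the set of points with bounded forward $\varphi^\gamma$-orbit.

**Lemma 4.1.** *Let $\gamma\in[\alpha,\beta]$ and $R\ge R_0$.*

(a) *If $r(y)\le R$ and $r(\varphi_s^\gamma y)\ge c_\epsilon R$ for some $s\ge0$, then $a^\gamma(\varphi^\gamma_sy)\ge1-\epsilon$. From time $s$ on, $r$ increases to infinity.*

(b) *If $r(y)>c_\epsilon R_0$ and $a^\gamma(y)>-1+\epsilon$, the forward orbit of $y$ stays in $\{r\ge R_0,\ a^\gamma>-1+\epsilon\}$.*

(c) *$\mathcal N^\gamma$ is closed. If $\gamma_m\to\gamma$, $y_m\to y$, $s_m\to\infty$, and the points $\varphi^{\gamma_m}_{s_m}y_m$ are bounded, then $y\in\mathcal N^\gamma$.*

(d) *Every forward orbit in $\mathcal N^\gamma$ converges to a point of $P$. For $p\in P$, the set $\mathcal N^\gamma$ misses $W^{-1}(W(p)+C_\gamma)$.*

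(e) *Near $p\in P$, the set $\mathcal N^\alpha$ is contained in $N_p$.*

*Proof.* On $\{r\ge R_0\}$ the flow is that of $H_\infty^\gamma$ composed with a dilation. So (∗) holds there, and $|\dot r/r-a^\gamma|\le2\epsilon$. In particular $|\dot r/r|\le2$.

(a) At the last time before $s$ when $r=R$, we have $a^\gamma>-1+\epsilon$, since otherwise $r$ would decrease. At least time $4/\epsilon$ passes between then and $s$. Apply (∗).

(b) The orbit cannot leave $\{r\ge R_0\}$ within time $4/\epsilon$. After that time $r$ increases, by (∗).

(c) By (a), an orbit segment with both ends in $\{r\le R\}$ lies in $\{r\le c_\epsilon R\}$. So does a bounded forward orbit starting in $\{r\le R\}$. Pass to the limit.

(d) By (3), $\operatorname{Re}(e^{-i\gamma}W)$ is a strict Lyapunov function off the finite set $P$. This gives convergence. If $W(y)\in W(p)+C_\gamma$ and $y$ flows to $q$, then $W(q)-W(p)\in C_\gamma$. This contradicts the choice of angles.

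(e) Otherwise there are points of $\mathcal N^\alpha$ tending to $p$ whose orbits leave a fixed small ball around $p$. A limit $y$ of their first exit points lies in $\mathcal N^\alpha$. Its backward orbit stays in the ball, so it tends to $p$. By (3), $W(y)\in W(p)+C_\alpha$, contradicting (d). ∎

### 4.3. The lift to $\mathbb T\times\mathbb R$

Put $H'=H^\gamma+\nu\chi$. The function
$$|\tau|\,H'(\theta,\xi/|\tau|)+\nu\tau t$$
equals $H^\gamma_\infty(\theta,\xi)+\nu\tau t$ for $|\xi|\ge3|\tau|$. It is therefore a smooth homogeneous Hamiltonian on $\dot T^*(\mathbb T\times\mathbb R)$. Its flow $\Phi^\gamma_s$ is complete, since $\dot t-\nu t$ is bounded. Let $K_s^\gamma$ be its quantization.

Hamilton's equations give $\dot\tau=-\nu\tau$ and the following description.

- On $\{\tau=0\}$, the point $(\theta,\xi)$ follows the flow of $H^\gamma_\infty$.
- On the rays of $\{\tau>0\}$, the point $y$ follows $\varphi^\gamma_s$. Both the function $\kappa^\gamma=H'(y)+\nu t$ and the standard contact form on $Y\times\mathbb R$ are multiplied by $e^{\nu s}$.

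For $p\in P$, let $\hat p^\gamma=(p,t_p^\gamma)$ be the fixed point defined by $\kappa^\gamma=0$.

## 5. Thimble sheaves

Let $p\in P$ lie over $\theta_p\in\mathbb T$. Let $\psi_p^\gamma$ be the quadratic polynomial near $\theta_p$ such that $\psi^\gamma_p(\theta_p)=-t_p^\gamma$ and the graph of $d\psi_p^\gamma$ passes through $p$ with tangent space $\ell_p^\gamma$. Extend it to $\mathbb T$ by a radial cutoff.

On this graph, $e^{-i\gamma}(W-W(p))$ is a real positive definite quadratic form plus higher-order terms. So, over a small punctured closed ball around $\theta_p$, the graph lies in the interior of $W^{-1}(W(p)+C_\gamma)$ for all $\gamma\in[\alpha,\beta]$. Let $D$ be the corresponding open ball.

Take a radial function $f\ge0$ with $\{f>0\}=D$ that is constant near $\theta_p$, and multiply it by a sufficiently small positive number. Use the same radius and profile for all $p$.

Let $B_p^\gamma$ be the resulting lens, with discs $L_c$ and centre $\hat p^\gamma$. By the smallness of $f$ and by (3), every $(y,t)\in\Phi^\gamma_s(L_c)$ with $s\ge0$ and $|c|\le1$ satisfies
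$$W(y)\in W(p)+C_\gamma\qquad\text{or}\qquad (y,t)=\big(p,\ t_p^\gamma+ce^{\nu s}f(\theta_p)\big).\tag{4}$$
Put $\mathcal B^\gamma_{p,s}=K^\gamma_sB^\gamma_p$. This sheaf has compact support, and
$$\dot{SS}\,\mathcal B^\gamma_{p,s}\subset\Phi^\gamma_s(L_{-1}\cup L_1)\subset\{\tau>0\}.$$

**Lemma 5.1.** *Fix $T$ and $R$. For all sufficiently large $s$, uniformly in $\gamma\in[\alpha,\beta]$, every $(y,t)\in\dot{SS}\,\mathcal B^\gamma_{p,s}$ with $|t|\le T$ satisfies $r(y)\ge R$ and $y\in S^\gamma$.*

*Proof.* Suppose the first assertion fails. Then there are $s_m\to\infty$, $\gamma_m\to\gamma$, and points $z_m\to z$ on the corresponding discs $L_{\pm1}$, such that the points $\Phi^{\gamma_m}_{s_m}z_m$ are bounded. It follows that $\kappa^\gamma(z)=0$, and by Lemma 4.1(c) that $z$ lies over $\mathcal N^\gamma$. By (4) and Lemma 4.1(d), $z$ lies over $p$. But there $\kappa^\gamma=\pm\nu f(\theta_p)\ne0$, a contradiction.

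For the second assertion we may enlarge $R$. Lemma 4.1(a) gives $a^\gamma(y)\ge1-\epsilon$, so $|W(y)|\ge(1-2\epsilon)R$. For large $R$, (4) then gives $|\arg(e^{-i\gamma}W(y))|\le2\mu$. ∎

Fix $s_0$ such that Lemma 5.1 holds for all $s\ge s_0$ and $p\in P$, with $T=1$ and $R=R_0$. Enlarge it so that always $e^{\nu s_0}f(\theta_p)>|t_p^\gamma|+1$. Define
$$A_p^\gamma=\mathcal B^\gamma_{p,s_0}|_{t=0}\in Sh(\mathbb T).$$
This restriction is noncharacteristic, so $A_p^\gamma\in Sh_{S^\gamma}$.

All our choices are $G$-invariant. By uniqueness in (F5), there are isomorphisms
$$g_*A_p^\gamma\cong A^\gamma_{gp}\tag{5}$$
satisfying the cocycle condition.

**Lemma 5.2.**

(a) *Let $\Omega\subset\dot Y$ be closed, conic and disjoint from $S^\gamma$. For $F\in Sh_\Omega$ and $s\ge s_0$,*
$$\operatorname{Hom}(A_p^\gamma,F)\cong \operatorname{Hom}(\mathcal B^\gamma_{p,s},\hat F).$$
*This functor commutes with colimits on $Sh_\Omega$.*

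(b) *For $F\in Sh_\Lambda$, we have $\operatorname{Hom}(A^\alpha_p,F)\cong \operatorname{Hom}(A_p^\beta,F)$.*

*Proof.* A point of $SS\hat F$ with $\tau>0$ has $t=0$ and $y\in SS\,F$. So by Lemma 5.1, $SS\hat F$ misses $\dot{SS}\,\mathcal B^\gamma_{p,s}$ for $s\ge s_0$. The isomorphism in (a) follows from Lemmas 2.4 and 2.3. The functor equals $\operatorname{Hom}(B_p^\gamma,K^\gamma_{-s_0}\hat F)$, so it commutes with colimits by (F2).

For (b), note that the lenses $B_p^\gamma$ are related by the shears $t\mapsto t+\psi_p^\alpha-\psi_p^\gamma$. So $\gamma\mapsto\mathcal B^\gamma_{p,s_0}$ is a family as in (F5). Its track misses $SS\hat F$, and Lemma 2.3 applies. ∎

## 6. Morphisms between thimbles

**Proposition 6.1.** *If $p\ne q$ and $\operatorname{ht}(p)\le \operatorname{ht}(q)$, then $\operatorname{Hom}(A_p^\alpha,A_q^\beta)=0$. The complex $\operatorname{Hom}(A^\alpha_p,A_p^\beta)$ has total dimension one.*

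*Proof.* Assume $\operatorname{ht}(p)\le \operatorname{ht}(q)$, allowing $p=q$. Write $\mathcal B_s=\mathcal B^\alpha_{p,s}$, $\mathcal B'=\mathcal B^\beta_{q,s_0}$ and $A'=A_q^\beta$.

Choose a smooth function $\lambda_0$ with $0\le\lambda_0'\le1$ that equals $t$ for $t\le-1$ and equals $0$ for $t\ge1$. Let $\lambda(t)=\lambda_0(t-t_1)$, with $t_1$ to be chosen, and put
$$Q=(\mathrm{id}\times\lambda)^*\mathcal B'.$$
By the choice of $s_0$, this pullback is noncharacteristic. So the covectors in $SS\,Q$ have the form $(\theta,t;\xi,\lambda'(t)\tau)$ with $(\theta,\lambda(t);\xi,\tau)\in SS\mathcal B'$. In particular:

- $SS\,Q\subset\{\tau\ge0\}$, and its nonzero covectors with $\tau=0$ lie over $S^\beta$.
- At a point $(y,t)$ with $\tau>0$, either $y$ lies in the projection of $\dot{SS}\mathcal B'$, or $y$ is an outward dilate of such a point in $S^\beta\cap\{r\ge R_0\}$. Such a dilation increases $\operatorname{ht}$.

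By (4), we therefore have $\operatorname{ht}(y)\ge \operatorname{ht}(q)$ on $SS\,Q\cap\{\tau>0\}$. Equality holds only at one point over $q$, which comes from $\Phi^\beta_{s_0}(L_{-1})$. If $p=q$, choose $t_1$ so that this point is $\hat p^\alpha$. Otherwise take $t_1=0$.

*Step 1: computing $\operatorname{Hom}(\mathcal B_s,Q)$.* On the forward $\Phi^\alpha$-images of the discs $L_c$ of $B_p^\alpha$, (4) gives $\operatorname{ht}\le \operatorname{ht}(p)$, with equality only over $p$. So these images miss $SS\,Q$, except at $\hat p^\alpha$ when $p=q$ and $c=0$. By Lemmas 2.3 and 2.5, for all $s\ge0$,
$$\operatorname{Hom}(\mathcal B_s,Q)\cong \operatorname{Hom}(B_p^\alpha,Q)\cong(\Gamma_{\{t+\psi_p^\alpha\ge0\}}Q)_{(\theta_p,t_p^\alpha)}.$$
This vanishes if $p\ne q$.

Suppose $p=q$. Near $\hat p^\alpha$, the sheaf $Q$ is a translate of $\mathcal B'$. By (F5) it is simple along a smooth Legendrian. On the projection of this Legendrian to $Y$, the function $\operatorname{ht}$ has a minimum at $p$. On $\ell_p^\alpha$ the Hessian of $\operatorname{ht}$ is negative definite. So the two are transverse, and (F4) shows that the microstalk has total dimension one.

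*Step 2: $\operatorname{Hom}(\mathcal B_s,Q)\cong \operatorname{Hom}(\mathcal B_s,\hat A')$ for large $s$.* For large $T$, both $Q$ and $\hat A'$ map to $A'\boxtimes k_{[T,\infty)}$. The fibres are $Q_{t<T}$ and $A'\boxtimes k_{[0,T)}$. Let $\mathcal G$ be either fibre.

The sheaf $\mathcal G$ has compact support and microsupport in $\{\tau\ge0\}$. Its nonzero covectors with $\tau=0$ lie over $S^\beta$, which misses $S^\alpha$. By compactness there is $\delta>0$ such that $\tau'\ge\delta|\xi|$ for all $(\theta,t;\xi,\tau')\in SS\,\mathcal G$ with $(\theta,\xi)\in S^\alpha$.

By Lemma 5.1, for large $s$ every nonzero covector of $SS\mathcal B_s$ over $\operatorname{supp}\mathcal G$ has $(\theta,\xi)\in S^\alpha$ and $\tau<\delta|\xi|$. Lemma 2.2 gives $\operatorname{Hom}(\mathcal B_s,\mathcal G)=0$, which proves Step 2.

Finally, $\operatorname{Hom}(\mathcal B_s,\hat A')\cong \operatorname{Hom}(A_p^\alpha,A')$ by Lemma 5.2(a). ∎

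## 7. Moving the thimbles onto $\Lambda$

**Proposition 7.1.** *For each $q\in P$ there is a morphism $A_q^\beta\to E_q$, with $E_q\in Sh_\Lambda$, that induces isomorphisms*
$$\operatorname{Hom}(E_q,F)\cong \operatorname{Hom}(A_q^\beta,F)\qquad(F\in Sh_\Lambda),$$
$$\operatorname{Hom}(A^\alpha_p,A_q^\beta)\cong \operatorname{Hom}(A_p^\alpha,E_q)\qquad(p\in P).$$

*Proof.* For $m\ge1$ put
$$\omega_m=2\pi-\pi/2^m,\qquad\Omega_m=\{|u-e^{i\omega_m}|\le2^{-m-2}\},$$
and let $\Omega_0=S^\beta$. We construct homogeneous Hamiltonian isotopies carrying $\Omega_m$ into $\Omega_{m+1}$. Each Hamiltonian will be positive on the track of $\Omega_m$, and each track will avoid $\Lambda\cup S^\alpha$. Note that $|u+1|\le1/20$ on $S^\alpha\cup S^\beta$.

*The case $m=0$.* Use $H_\infty^{\omega_1}=-\operatorname{Re}W_\infty$. It is positive on $S^\beta$, negative on $\Lambda$, and conserved along its flow. So it is positive on the track, and the track avoids $\Lambda$.

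By (1), $W_\infty$ moves downward in the left half-plane, so its argument increases. The argument therefore stays at least $\beta-2\mu>\alpha+2\mu$, and the track avoids $S^\alpha$. By (∗), after time $4/\epsilon$ we have $|u-e^{i\omega_1}|\le\sqrt{2\epsilon}<1/8$.

*The case $m\ge1$.* Apply Proposition 3.1 again, with accuracy $\epsilon_m=\min(\epsilon,2^{-2m-7})$. Use the Hamiltonian $H_\infty^{\omega_{m+1}}$ of this new potential. Since $\sin(\pi/2^{m+1})\ge2^{-m}$, (W1) shows that it is positive on $\Omega_m$ and negative on $\Lambda$. So again it is positive on the track, and the track avoids $\Lambda$.

By (∗), the flow carries $\Omega_m$ into $\Omega_{m+1}$ in time $4/\epsilon_m$. Also by (∗), the track lies in
$$\{a^{\omega_{m+1}}\ge\cos(\pi/2^{m+1})-2^{-m-2}\}.\tag{6}$$
The bound in (6) exceeds $1/2$, whereas $a^{\omega_{m+1}}<0$ on $S^\alpha$. So the track avoids $S^\alpha$.

Quantizing these isotopies and applying Lemma 2.3 gives morphisms
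$$A_q^\beta=A_0\to A_1\to A_2\to\cdots,\qquad A_m\in Sh_{\Omega_m}.$$
They become isomorphisms under $\operatorname{Hom}(-,F)$ for $F\in Sh_\Lambda$, and under $\operatorname{Hom}(A_p^\alpha,-)$.

Put $E_q=\operatorname{colim}A_m$. The sets $\Omega_m$ accumulate only on $\Lambda$, so $E_q\in Sh_\Lambda$ by (F2). The first isomorphism is now immediate. The second follows from Lemma 5.2(a), applied to the closed set $\Lambda\cup\bigcup_m\Omega_m$. ∎

## 8. Generation

**Proposition 8.1.** *If $F\in Sh_\Lambda$ and $\operatorname{Hom}(A_p^\alpha,F)=0$ for all $p\in P$, then $F=0$.*

*Proof.* We drop the superscript $\alpha$. For $m\in\mathbb N$ put $\mathcal F_m=K_{-m}\hat F$, and define
$$\mathcal F_\infty=\operatorname{Cone}\Big(\bigoplus_m\mathcal F_m\to\prod_m\mathcal F_m\Big).$$
This sheaf is unchanged if finitely many terms are omitted. In particular $K_1\mathcal F_\infty\cong\mathcal F_\infty$.

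Let $\Xi_m$ be the closure of $\bigcup_{s\ge m}\Phi_{-s}(\dot{SS}\hat F)$ in $\dot T^*(\mathbb T\times\mathbb R)$, and let $\Xi_\infty=\bigcap_m\Xi_m$. These sets lie in $\{\tau\ge0\}$. By (F2), $\dot{SS}\mathcal F_\infty\subset\Xi_\infty$.

Let $B$ be cohomologically constructible and compactly supported, with $\dot{SS}B\cap\Xi_\infty=\emptyset$. By compactness, $\dot{SS}B$ misses some $\Xi_m$. So (F2) gives, in each degree,
$$H^j\operatorname{Hom}(B,\mathcal F_\infty)=\prod_mH^j\operatorname{Hom}(B,\mathcal F_m)\Big/\bigoplus_mH^j\operatorname{Hom}(B,\mathcal F_m).\tag{7}$$
We shall use repeatedly that $a=\cos\alpha\le-1+\epsilon$ on $\Lambda$.

*Step 1: every point $(y,t)$ of $\Xi_\infty\cap\{\tau>0\}$ has $y\in\mathcal N$ and $\kappa=0$.* Such a point is a limit of points $\Phi_{-s_m}(y_m,0)$ with $y_m\in SS\,F$ and $s_m\to\infty$. By Lemma 4.1(a), the $y_m$ are bounded. Lemma 4.1(c) gives $y\in\mathcal N$, and the contraction of $\kappa$ gives $\kappa=0$.

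*Step 2: $SS\mathcal F_\infty\subset\{\tau=0\}$.* By Step 1 and Lemma 4.1(e), near $\hat p$ the set $\Xi_\infty$ lies in
$$\hat N_p=\{y\in N_p,\ \kappa=0\}.$$
This is an $n$-dimensional stable manifold of a flow that expands the contact form, so it is Legendrian. By (3), $\operatorname{Re}(e^{-i\alpha}W)$ has a maximum at $p$ on $N_p$. Its Hessian is positive definite on $\ell_p$. So $N_p$ is transverse to $\ell_p$.

By Step 1, (4) and Lemma 4.1(d), the discs $L_c$ of $B_p$ meet $\Xi_\infty$ at most in $\hat p$. By Lemma 2.5, $\operatorname{Hom}(B_p,\mathcal F_\infty)$ is therefore the microstalk of $\mathcal F_\infty$ at $\hat p$.

For $m\ge s_0$, Lemma 5.2(a) gives
$$\operatorname{Hom}(B_p,\mathcal F_m)\cong\operatorname{Hom}(A_p,F)=0.$$
So the microstalk vanishes by (7), and $\hat p\notin SS\mathcal F_\infty$ by (F4).

The set $\dot{SS}\mathcal F_\infty$ is closed and $\Phi_1$-invariant. By Step 1 and Lemma 4.1(d), each of its rays with $\tau>0$ converges under iteration to some $\hat p$. So there are no such rays.

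*Step 3: recovering the stalks of $F$.* On $\{\tau>0\}$ we have $\dot t=\nu t+O(1)$. So $t$ is uniformly bounded along backward orbits starting at $t=0$. Choose $T$ with $|t|<T$ on $\Xi_0\cap\{\tau>0\}$.

On $\Xi_0\cap\{\tau=0\}$ we have $a\le-1+\epsilon$. For backward orbits inside $\{\tau=0\}$ this follows from (∗). For limits of points with $\tau>0$ it follows from Lemma 4.1(b). Hence $\operatorname{Re}u\ge1-2\epsilon$ on $\Xi_0\cap\{\tau=0\}$.

By the choice of $\epsilon$, the sheaf $\mathcal T_i=k_{O_i\times[-T,T)}$ therefore has $\dot{SS}\mathcal T_i\cap\Xi_0=\emptyset$. Lemmas 2.3 and 2.4, together with (2), give
$$\operatorname{Hom}(\mathcal T_i,\mathcal F_m)\cong \operatorname{Hom}(\mathcal T_i,\hat F)=F_{x_i}\qquad\text{for all }m.$$

On the other hand, Step 2 shows that $\mathcal F_\infty$ is pulled back from $\mathbb T$ [KS, 5.4.5]. Since $\pi_!\mathcal T_i=0$, we get $\operatorname{Hom}(\mathcal T_i,\mathcal F_\infty)=0$. Now (7) forces $F_{x_i}=0$ for every $i$, so $F=0$. ∎

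## 9. Proofs of the main results

**Proof of Theorem A.** By Proposition 7.1, $E_p$ corepresents $\operatorname{Hom}(A_p^\beta,-)$ on $Sh_\Lambda$. It is compact by Lemma 5.2(a). So Theorem 2.1 identifies it with an object of $D^b(X)$.

By Proposition 7.1 and Lemma 5.2(b),
$$\operatorname{Hom}(E_p,E_q)\cong \operatorname{Hom}(A_p^\beta,E_q)\cong \operatorname{Hom}(A_p^\alpha,E_q)\cong \operatorname{Hom}(A^\alpha_p,A_q^\beta).$$
Proposition 6.1 now gives assertion 1, since a one-dimensional endomorphism algebra is spanned by the identity.

The exceptional collection generates an admissible subcategory of $D^b(X)$. Its right orthogonal is zero by Lemma 5.2(b) and Proposition 8.1. This proves assertion 2.

Assertion 3 follows from (5), the Yoneda lemma, and the equivariance in Theorem 2.1. ∎

**Lemma 9.1.** *If $X$ is a smooth variety, every automorphism of $X_{k^s}$ permutes the isomorphism classes of the base changes of the $E_p$. It does so in the same way as some element of $G$.*

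*Proof.* By Demazure's theorem ([De]; see also [Du, §4]), the automorphism group scheme is smooth and $G$ surjects onto its component group. It remains to show that the identity component $\mathcal A$ fixes each exceptional object $E$.

Let $\mathcal E$ be the pullback of $E$ by the action map $\mathcal A\times X\to X$. The perfect complex $\mathcal P=\mathrm{pr}_{1*}\mathcal Hom(\mathrm{pr}_2^*E,\mathcal E)$ has fibre $k^s$ at the identity. So the evaluation map $\mathcal P\boxtimes E\to\mathcal E$ is an isomorphism over the identity. By properness it is an isomorphism over an open neighbourhood of the identity. The $k^s$-points of this neighbourhood generate $\mathcal A(k^s)$. ∎

**Proof of Corollary B.** Identify $X'_{k^s}$ with $X_{k^s}$, where $X$ is split over $k$. The two Galois actions differ by automorphisms of $X_{k^s}$. The $E_p$ are defined over $k$, so by Lemma 9.1 the Galois action of $X'$ permutes their base changes. Their classes form a permutation basis of $K_0(X'_{k^s})$.

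By the descent theorem of [BDM, §2], a Galois-stable full exceptional collection on $X'_{k^s}$ yields a full exceptional collection on $X'$ whose endomorphism algebras are division algebras. This gives the semiorthogonal decomposition. The formula for $K_*$ follows by additivity. ∎

**Proof of Corollary C.** By Lemma 9.1, $\Gamma$ preserves the semiorthogonal decomposition of $D^b(X)$ into the blocks given by the $G$-orbits. An invariant decomposition induces a decomposition of $D^b([X/\Gamma])$ into the equivariant categories of the blocks [El].

Each block is generated by mutually orthogonal exceptional objects permuted by $\Gamma$. Its equivariant category is therefore a product of derived categories of twisted group algebras of stabilizers. These algebras are semisimple over $\mathbb C$, so their simple modules form a full exceptional collection. ∎

**Remark.** The $E_p$ are complexes. We do not claim that they are sheaves or that the collection is strong. Projectivity is used in Proposition 3.1, and we do not treat complete non-projective fans.
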